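\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\W}{\mathsf W}
\newcommand{\nn}{\mathfrak n}
\newcommand{\se}{\mathsf e}
\newcommand{\dconv}{\stackrel{d}{\to}}
\DeclareMathOperator{\avg}{avg}

\begin{document}
\title[The empirical 1-Wasserstein distance in two dimensions]{Limit distribution of the empirical\\ 1-Wasserstein distance in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Null limit distributions for the empirical $1$-Wasserstein distance between continuous laws are available on the line, and in higher dimensions after slicing or smoothing. We derive the null limit distribution of the unregularized distance for uniform samples on the two-dimensional torus. This is the periodic case of the Ajtai--Koml\'os--Tusn\'ady matching problem. The fluctuations have order $(n\log n)^{-1/2}$, and the limit is a weighted sum of centered chi-squared variables, scaled by a constant that is determined by a Monge--Amp\`ere equation on the disc. The result covers one and two samples and comes with a convergence rate. It implies that the $1$-Wasserstein test has power against alternatives at distance $n^{-1/2}$. The proof shows that averaging over small scales turns the cost $|x|$ into a quadratic cost, so that the Kantorovich potential is asymptotically linear in the data.
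\end{abstract}
\maketitle

\section{Introduction}

A test based on the $1$-Wasserstein distance $\W_1$ is calibrated by the law of the empirical distance under the null. On the line, the limit law is classical \cite{dBGM}. In dimension two and higher, the class of $1$-Lipschitz functions is not Donsker, and the functional delta method does not apply. Goldfeld, Kato, Rioux and Sadhu \cite{GKRS} obtain null limit laws in every dimension by slicing or smoothing $\W_1$, which restores the Donsker property. This leaves the question for the distance itself. Null limits for unregularized transport are among the open problems listed in \cite{survey}.

The plane is the critical case. Ajtai, Koml\'os and Tusn\'ady \cite{AKT} showed that the mean distance has order $\sqrt{\log n/n}$, because all of the roughly $\log n$ dyadic scales contribute. Two advances were made in 2026. Armegioiu, Goldman, Grotto and Trevisan \cite{AGGT} proved on the torus that the rescaled mean converges. Feng and Mordant \cite{FM} found the null limit law for the quadratic cost, whose linearization is a Poisson equation. The cost $|x-y|$ has no such linearization. To our knowledge, even the order of its fluctuations was unknown: the Efron--Stein inequality gives only the upper bound $n^{-1/2}$.

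This paper determines the order and the limit law. For the empirical measure $\hat\mu_n$ of $n$ points drawn from the uniform law $\lambda$ on $\R^2/\Z^2$, we prove that
\[
\sqrt{n\log n}\,\big(\W_1(\hat\mu_n,\lambda)-\E\W_1(\hat\mu_n,\lambda)\big)\dconv 2\pi\mathsf c\sum_{k\in\Z^2\setminus\{0\}}\frac{Z_k^2-1}{4\pi^2|k|^2},
\]
where the $Z_k$ are independent standard normal variables and $\mathsf c>0$ is defined in Section \ref{sec:profile}. The contributions are as follows.
\begin{itemize}[leftmargin=5mm]
\item \textbf{Limit distributions (Theorem \ref{thm:main}):} The limit law holds with a rate, for one sample and for two samples of arbitrary sizes. The case of equal sizes is the minimum-length bipartite matching problem.
\item \textbf{Testing (Corollary \ref{cor:power}):} The $\W_1$ test detects perturbations of size $n^{-1/2}$, although its null mean is of larger order.
\item \textbf{Linear response (Proposition \ref{prop:linear}):} Up to a relative error tending to zero, the Kantorovich potential is a deterministic multiple of the solution of the Poisson equation.
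\end{itemize}

The proof is a renormalization argument. We define the effective cost of carrying a mean flux through the noise below a given scale. As the scale grows, this cost approximately solves a parabolic Monge--Amp\`ere equation. An improvement of flatness shows that it is quadratic near zero flux. The remaining error is still larger than the fluctuations. We remove it by applying the monotonicity of optimal transport to two coupled samples.

Section \ref{sec:back} collects background material, and Section \ref{sec:main} states the main results. Section \ref{sec:frame} develops the renormalization framework, and Section \ref{sec:concl} concludes. The proofs are in Appendices \ref{app:A}--\ref{app:D}.

\section{Background and Preliminaries}\label{sec:back}

\subsection{Notation}
Let $\T=\R^2/\Z^2$ carry the geodesic distance and the Lebesgue measure $\lambda$. Integrals with no measure indicated are taken against $\lambda$. We write $\gamma(\phi)=\int\phi\,d\gamma$, and $\|\cdot\|_1$ denotes both the $L^1$ norm and the total variation. Put $\Lambda_k=4\pi^2|k|^2$ and $b[\gamma]=\nabla(-\Delta)^{-1}\gamma$. The letters $Z,Z'$ denote standard Gaussian vectors in $\R^2$, independent of everything else. Constants $c,C>0$ do not depend on the sample sizes, and $n$ is large. Set
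\[
L=\log n,\qquad q=(\log L)^2,\qquad K_t=e^{4\pi t},\qquad T=\frac{L}{8\pi}-2q .
\]
The symbol $\nn$ stands for any quantity that is $O(L^{-N})$ for every $N$, uniformly in the other parameters. Examples are $e^{-cq}$ and $L^CK_t/K_{t+q}$. A random quantity is \emph{negligible} if its expected norm is $\nn$.

A field on $\T$ has \emph{level $t$} if its Fourier coefficients vanish for $|k|\ge K_t$. Let $S_t$ be the Fourier multiplier $\varphi(k/K_t)$. Here $\varphi$ is smooth and radial, takes values in $[0,1]$, equals $1$ on $\{|k|\le 1/2\}$, and is supported in $\{|k|<1\}$. The operators $S_t$ are uniformly bounded on $L^p$ for $1\le p\le\infty$, and $\|f-S_tf\|_p\le CK_t^{-1}\|\nabla f\|_p$. A field $f$ of level $t$ satisfies Bernstein's inequality $\|\nabla f\|_p\le CK_t\|f\|_p$.

\subsection{Wasserstein distances}
For a signed measure $\gamma$, let
\[
\|\gamma\|_*=\sup\Big\{\gamma(\phi):\ |\nabla\phi|\le1,\ \int\phi=0\Big\},
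\]
so that $\W_1(\mu,\nu)=\|\mu-\nu\|_*$. If $\gamma$ has total mass zero, then $\|\gamma\|_*$ is also the minimum of $\|J\|_1$ over vector measures with $-\nabla\cdot J=\gamma$. Since the kernel of $S_t\nabla\Delta^{-1}\nabla\cdot$ has $L^1$ norm $O(1+t)$, it follows that
\begin{equation}\label{eq:CZ}
\|S_tb[\gamma]\|_1\le C(1+t)\|\gamma\|_* .
\end{equation}
We also need the problem with prescribed mean flux $j\in\R^2$. By convex duality,
\begin{equation}\label{eq:V}
\begin{split}
V(\gamma,j)&:=\min\{\|J\|_1:\ -\nabla\cdot J=\gamma,\ J(\T)=j\}\\
&\phantom{:}=\max\{g\cdot j+\gamma(\phi):\ g\in\R^2,\ |g+\nabla\phi|\le1\}.
\end{split}
\end{equation}
The function $V$ is jointly convex, $2$-Lipschitz in $\gamma$ for $\|\cdot\|_*$, and $1$-Lipschitz in $j$. Optimizers are always chosen measurably.

\begin{remark}[Literature review]
The delta method gives null limits for $\W_1$ on finite spaces \cite{SM}, and more generally whenever the dual class is Donsker \cite{HKSM,GKRS}. Central limit theorems at rate $\sqrt n$, such as \cite{dBL}, degenerate under the null. For the quadratic cost in two dimensions, the Poisson equation was proposed in \cite{CLPS} and justified at leading order in \cite{AST}. The constant term of the mean was found in \cite{Xu}. Ledoux \cite{Led} obtained the weighted chi-squared law for smoothed empirical measures. The smoothing was removed in \cite{FM}, which treats $\W_2^2$ in dimensions two to four, and \cite{Feng} treats the higher dimensions. For power costs in the plane, \cite{AGGT} establishes and characterizes the leading constant of the mean. We claim no priority for that constant or for the equation that describes it. Our proofs do not use these works.
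\end{remark}

\subsection{A Monge--Amp\`ere profile}\label{sec:profile}

\begin{lemma}[Profile]\label{lem:profile}
There is a unique continuous, radial, concave function $h$ on the closed unit disc that is smooth and positive inside, vanishes on the boundary, and solves $h^2\det D^2h=4$. Let $c_*=h(0)$ and $f(j)=\max_{|g|\le1}[h(g)+g\cdot j]$. The following hold.
\begin{enumerate}
\item[(i)] $|\nabla (h^2)|\le4$, $\ cI\le-D^2h\le Ch^{-2}I$, and $|D^3h|\le Ch^{-C}$.
\item[(ii)] The function $f$ is smooth and radial, with $f(0)=c_*$ and $D^2f\le D^2f(0)=(c_*/2)I$. Moreover,
\[
c(1+|j|)^{-6}I\le D^2f\le C(1+|j|)^{-1}I,\qquad |D^3f|\le C(1+|j|)^C.
\]
\item[(iii)] The function $\bar F(\tau,j)=\sqrt\tau f(j/\sqrt\tau)$ satisfies $\bar F\ge|j|$ and $\partial_\tau\bar F=(\det D_j^2\bar F)^{1/2}$.
\end{enumerate}
\end{lemma}

The constant in our results is $\mathsf c=c_*/\sqrt{8\pi}$.

\section{Limit Distributions under the Null}\label{sec:main}

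Let $\hat\mu_n$ and $\hat\nu_{n'}$ be the empirical measures of independent i.i.d.\ samples $X_1,\dots,X_n$ and $Y_1,\dots,Y_{n'}$ from $\lambda$, with $n'\ge n$. Let $G$ be the mean-zero Green function of $-\Delta$ on $\T$, and put
\[
\mathcal Z=\sum_{k\in\Z^2\setminus\{0\}}\frac{Z_k^2-1}{\Lambda_k}.
\]
The series converges in $L^2$.

\begin{theorem}[Limit distribution for $\W_1$]\label{thm:main}
Let $\W$ denote either $\sqrt n\,\W_1(\hat\mu_n,\lambda)$ or $\sqrt{nn'/(n+n')}\,\W_1(\hat\mu_n,\hat\nu_{n'})$. There is $\alpha>0$ such that the following hold as $n\to\infty$, uniformly in $n'\ge n$.
\begin{enumerate}
\item[(i)] The variables $\W$ and $\mathcal Z$ can be coupled so that
\[
\E\Big|\sqrt{\log n}\,(\W-\E\W)-2\pi\mathsf c\,\mathcal Z\Big|=O\big((\log n)^{-\alpha}\big).
\]
\item[(ii)] We have $\E\W=\mathsf c\sqrt{\log n}\,\big(1+O((\log n)^{-\alpha})\big)$.
\item[(iii)] In the one-sample case,
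\[
\sqrt{\log n}\,(\W-\E\W)=\frac{2\pi\mathsf c}{n}\sum_{i\ne j}G(X_i-X_j)+o_\Prob(1).
\]
\end{enumerate}
\end{theorem}

For $n'=n$, Part (i) describes the minimum total length $M_n$ of a perfect matching between the two samples:
\[
\sqrt{\frac{\log n}{n}}\,(M_n-\E M_n)\dconv 2\sqrt2\,\pi\mathsf c\,\mathcal Z .
\]
Part (ii) is a by-product. For $n'=n$, it is the limit theorem of \cite{AGGT} for the linear cost, with a rate.

\begin{corollary}[Local power]\label{cor:power}
Let $u$ be bounded with $\int u=0$, and let $(u_k)$ be its coefficients in the real Fourier basis. Let $\mathsf m_n$ be the null mean of $\W_1(\hat\mu_n,\lambda)$. If the sample is drawn from the density $1+u/\sqrt n$, then
\[
\sqrt{n\log n}\,\big(\W_1(\hat\mu_n,\lambda)-\mathsf m_n\big)\dconv2\pi\mathsf c\sum_{k\ne0}\frac{(Z_k+u_k)^2-1}{\Lambda_k}.
\]
In particular, the limiting power of the $\W_1$ test exceeds its level whenever $u\ne0$.
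\end{corollary}

\begin{remark}[Comparison with \cite{FM}]
Feng and Mordant show that the centered statistic $n\W_2^2(\hat\mu_n,\lambda)$ equals $n^{-1}\sum_{i\ne j}G(X_i-X_j)+o_\Prob(1)$. By Part (iii), the $\W_1$ and $\W_2$ tests of uniformity on $\T$ therefore reach the same decision with probability tending to one. This holds under the null and under contiguous alternatives.
\end{remark}

\section{Renormalization Framework}\label{sec:frame}

\subsection{Gaussian reduction and decoupling}
Let $\Xi$ be $\sqrt n(\hat\mu_n-\lambda)$ or $\sqrt{nn'/(n+n')}(\hat\mu_n-\hat\nu_{n'})$, so that $\W=\|\Xi\|_*$. Let $1/a$ be the power of two in $[K_{T+q},2K_{T+q})$. \emph{Grid translations} are translations by $a\Z^2$.

\begin{lemma}[Gaussian reduction]\label{lem:gauss}
On an extended probability space, there are independent $\zeta$ and $\eta$ with $\E\|\Xi-\zeta-\eta\|_*=\nn$. Here $\zeta$ is white noise restricted to the frequencies $0<|k|<K_T$. The random measure $\eta$ is centered, has total mass zero, and satisfies $\E\|\eta\|_1<\infty$. In addition:
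\begin{enumerate}
\item[(a)] $\E\|\eta\|_*\le C\sqrt q$;
\item[(b)] the law of $\eta$ is invariant under grid translations and under rotation by $\pi/2$;
\item[(c)] $\log\E e^{\Psi(\eta)-\E\Psi(\eta)}\le C\,\mathrm{Lip}(\Psi)^2/K_T^2$ for every $\Psi$ that is Lipschitz for $\|\cdot\|_*$.
\end{enumerate}
\end{lemma}

Let $\zeta_{s,t}$ be the part of $\zeta$ with $K_s\le|k|<K_t$. Put
\[
\xi=\zeta+\eta,\qquad \xi^t=\zeta_{t,T}+\eta,\qquad b_t=b[\zeta_{0,t}].
\]
Thus $\xi^t$ is the noise at scales finer than $1/K_t$. The vector $b_t(x)$ is Gaussian, and its covariance is $t+O(1)$ times the identity. By (a), $\E\|\xi^t\|_*\le C\sqrt{T-t+q}$. By Gaussian concentration, $\xi^t$ satisfies (c) with $K_t$ in place of $K_T$. Finally, (c) shows that for $t\le T/3$ the field $S_tb[\eta]$ is negligible in every $L^p(\Prob\otimes\lambda)$.

The next lemma makes coarse features of an optimizer independent of the fine noise.

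\begin{lemma}[Decoupling]\label{lem:dec}
Let $s+q\le t\le T$. Let $Y$ be a random field of level $s$ such that $\E\|Y\|_1^p\le C_pL^{Cp}$ for all $p$. There is a function $Y^\circ$ of $Y$, also of level $s$, such that $\|Y^\circ-Y\|_{C^1}$ is $O(1/n)$ in every $L^p(\Prob)$, and surely on $\{\|Y\|_1\le n\}$. Moreover, there is a copy $(\tilde\zeta_{t,T},\tilde\eta)$ of $(\zeta_{t,T},\eta)$ that is independent of $(Y^\circ,\zeta_{0,t})$ and whose sum $\tilde\xi^t$ satisfies $\E\|\xi^t-\tilde\xi^t\|_*=\nn$.
\end{lemma}

\subsection{Effective costs}
Define $F_t(j)=\E V(\xi^t,j)$. This function is convex, $1$-Lipschitz, and invariant under rotation by $\pi/2$. By Jensen's inequality it is nonincreasing in $t$. It also satisfies
\begin{equation}\label{eq:crude}
|j|\le F_t(j)\le|j|+C\sqrt{T-t+q}.
\end{equation}
For $|g|\le1$, let $H_t(g)$ be the supremum of $\E\xi^t(\phi)$ over random pairs $(g_0,\phi)$ with $g_0\in\R^2$, $\E g_0=g$ and $|g_0+\nabla\phi|\le1$. Then $H_t$ is concave and $0\le H_t\le C\sqrt L$. By \eqref{eq:V},
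\[
F_t(j)=\sup_{|g|\le1}[H_t(g)+g\cdot j],\qquad H_t(g)=\inf_j[F_t(j)-g\cdot j]\quad(|g|<1).
\]
We extend $H_t$ and $h$ by zero outside the unit disc.

\begin{proposition}[Homogenization]\label{prop:hom}
Let $4q\le t\le T$. Let $u$ and $g$ be random vector fields independent of $\xi^t$.
\begin{enumerate}
\item[(i)] If $u$ has level $t-3q$, then
\[
\E V\Big(\xi^t-\nabla\cdot u,\int u\Big)\le\E\int F_t(u)+\nn(1+\E\|u\|_1).
\]
\item[(ii)] Suppose that $|g|\le1-1/L$ and $|\nabla g|\le CK_{t-3q}$. Then there is a Lipschitz function $\phi$, determined by $(g,\xi^t)$, such that
\[
|g+\nabla\phi|\le1,\qquad\|\phi\|_\infty\le C/K_{t-q},\qquad\E\xi^t(\phi)\ge\E\int H_t(g)-\nn .
\]
\end{enumerate}
\end{proposition}

Part (i) requires a gap between the frequencies of $u$ and those of $\xi^t$, and the true noise has no such gap. We remove this requirement by writing the noise as a convex combination of noises that do have gaps.

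\begin{proposition}[Recursion]\label{prop:rec}
Let $q\le s$ and $s+4q\le t\le T-4q^2$.
\begin{enumerate}
\item[(i)] If $u$ has level $t$ and is independent of $(\zeta_{t,T},\eta)$, then
\[
\E V\Big(\xi^t-\nabla\cdot u,\int u\Big)\le\E\int F_t(u+\sqrt{50q}\,Z)+\nn(1+\E\|u\|_1).
\]
\item[(ii)] If $0<\Sigma\le LI$ is a symmetric matrix with $\det\Sigma=1$, then
\[
F_s(j)\le\E F_t\big(j+\sqrt{t-s}\,\Sigma^{1/2}Z'+\sqrt{50q}\,Z\big)+\nn(1+|j|).
\]
\item[(iii)] Let $L^{-1}I\le B\le LI$ be symmetric. Put $v=t-s-4q$ and $\Gamma=v(\det B)^{-1/2}B^{-1}$. If $|g|\le1-2/L$ and $\|\Gamma\|^{1/2}\le L^{-\delta}(1-|g|)$ for a fixed $\delta>0$, then
\[
H_s(g)\ge\E H_t(g+\Gamma^{1/2}Z)+2v(\det B)^{-1/2}-\nn .
\]
\end{enumerate}
\end{proposition}

\subsection{Regularity of the effective cost}
Parts (ii) and (iii) act as a monotone scheme, in the sense of \cite{BS}, for the equation in Lemma \ref{lem:profile}(iii). This gives a first approximation of $F_t$.

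\begin{proposition}[First-order asymptotics]\label{prop:first}
There is $\alpha_0\in(0,1/2)$ such that, for $q\le t<T$ and all $j$,
\[
|F_t(j)-\bar F(T-t,j)|\le CL^{1/2-\alpha_0}+\nn|j| .
\]
\end{proposition}

The fluctuations involve fluxes of size one and costs of size $L^{-1/2}$, so this estimate is far too coarse. We refine it by an improvement of flatness in the spirit of Savin \cite{Savin}.

\begin{proposition}[Quadratic approximation]\label{prop:quad}
Let $m=L^{\alpha_0/30}$ and $A=m^{1/100}$. There are numbers
\[
\se=c_*\sqrt T\,(1+O(L^{-c})),\qquad\sigma=\frac{c_*}{2\sqrt T}\,(1+O(L^{-c}))
\]
such that, for $q\le t\le2m$,
\begin{align}
F_t(j)&\le\se+\sigma\big(\tfrac12|j|^2-t+A+|j|^2\mathbf 1_{\{|j|>m^5\}}\big),&&j\in\R^2,\label{eq:Fup}\\
H_t(\sigma y)&\ge\se-\sigma\big(\tfrac12|y|^2+t+A\big),&&|y|\le m^5/2.\label{eq:Hlow}
\end{align}
\end{proposition}

\subsection{Linear response}
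Let $\phi$ and $J$ be an optimal potential and an optimal flux for $\|\xi\|_*$, with $\int\phi=0$. By averaging over grid translations, we may choose them to commute with these translations. Their deviations from the linear theory are
\[
v_t=S_t\big(\sigma^{-1}\nabla\phi-b[\xi]\big),\qquad w_t=S_t\big(J-b[\xi]\big).
\]
The field $v_t$ is a gradient, and $w_t$ is divergence free.

\begin{proposition}[Energy bounds]\label{prop:energy}
We have $|\E\|\xi\|_*-\se|\le C\sigma A$ and
\[
\E\int|v_m|^2+\E\int\min\{|w_m|^2,\,m^4|w_m|\}\le CA .
\]
\end{proposition}

The bound $CA$ diverges, but it is shared among $m\gg A$ scales. Hence there is a long range of scales in which $v$ and $w$ hardly change. In that range we combine a div-curl identity \cite{Murat} with Minty's monotonicity argument \cite{Minty} to show that $v-w$ is close to a pointwise function of a Gaussian field. Such a function has almost no low frequencies.

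\begin{proposition}[Linear response]\label{prop:linear}
We have $\E\|\phi-\sigma(-\Delta)^{-1}\zeta\|_2\le C\sigma m^{-1/100}$.
\end{proposition}

Since $\phi$ is the gradient of $\|\zeta+\eta\|_*$ with respect to $\zeta$, Theorem \ref{thm:main} then follows from a Gaussian Poincar\'e inequality.

\section{Concluding Remarks}\label{sec:concl}
We have obtained the null limit law of the unregularized $1$-Wasserstein distance on the two-dimensional torus. Three questions remain open. First, the statistic is centered at its mean, and Theorem \ref{thm:main}(ii) is not precise enough to replace that mean by a formula. For testing this is harmless, since the null mean can be simulated. Second, the proof uses translation invariance, so it does not cover the square or nonuniform densities. Third, we expect the same limit, up to scaling, for every $\W_p$. Our argument relies on the flux formulation, which is exact only for $p=1$.

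\appendix

\section{Proofs for Sections \ref{sec:back} and \ref{sec:main}}\label{app:A}

\subsection{Proof of Lemma \ref{lem:profile}}
Write $h=y(r^2)$ and $p=-h'(r)$. The equation reads $(p^2)'=8r/h^2$ with $p(0)=0$, that is,
\[
y'(\rho)=-\Big(\int_0^1y(\rho s)^{-2}\,ds\Big)^{1/2}.
\]
Given $y(0)>0$, Picard iteration gives a unique smooth solution for as long as $y>0$. Its derivatives are bounded by powers of $1/y$. Since $y'\le-1/y(0)$, the solution reaches zero. The equation is invariant under $y\mapsto\beta y(\cdot/\beta^2)$, so exactly one value of $y(0)$ places the zero at $\rho=1$.

The eigenvalues of $-D^2h$ are $p/r$ and $p'=4r/(h^2p)$. The integral equation gives $2/c_*\le p/r\le2/h$, and hence $2/h\le p'\le2c_*/h^2$. This proves concavity and (i).

Next, $(p^3)'=12r(1/h)'$, so $p^3\ge6(1/h-1/h(\tfrac12))$ for $r\ge\frac12$. Therefore $-\nabla h$ is a diffeomorphism of the open disc onto $\R^2$, and $c(1+p)^{-3}\le h\le2/p$. At $j=-\nabla h(g)$ we have $|j|=p$ and $D^2f=(-D^2h)^{-1}$, which gives (ii). For (iii), note that $\bar F(\tau,j)=\max_g[\sqrt\tau h(g)+g\cdot j]$. At the maximizer, both sides of the equation equal $h/(2\sqrt\tau)$. \qed

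\subsection{Proof of Theorem \ref{thm:main}}
Let
\[
\Psi=\|\zeta+\eta\|_*-\frac\sigma2\sum_{0<|k|<K_T}\frac{|\hat\zeta(k)|^2}{\Lambda_k}.
\]
The field $\zeta$ is a standard Gaussian vector in a finite-dimensional subspace of $L^2(\lambda)$. Almost everywhere, $\nabla_\zeta\Psi$ is the projection of $\phi-\sigma(-\Delta)^{-1}\zeta$ onto that subspace. The Maurey--Pisier inequality \cite{Pisier} states that $\E|F-\E F|\le C\E|\nabla F|$ for locally Lipschitz functions $F$ of a standard Gaussian vector, with $C$ universal. We apply it conditionally on $\eta$. By Proposition \ref{prop:linear},
\[
\E\big|\Psi-\E[\Psi\mid\eta]\big|\le C\sigma m^{-1/100}.
\]
The function $\E[\Psi\mid\eta]$ is $1$-Lipschitz in $\eta$, so its fluctuation is negligible by Lemma \ref{lem:gauss}(c). Also $\E|\W-\|\xi\|_*|=\nn$. Hence
\begin{equation}\label{eq:rep}
\E\Big|\W-\E\W-\frac\sigma2\sum_{0<|k|<K_T}\frac{|\hat\zeta(k)|^2-1}{\Lambda_k}\Big|\le C\sigma m^{-1/100}.
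\end{equation}
The sum is within $C/K_T$ in $L^2$ of a copy of $\mathcal Z$, and $\sqrt L\,\sigma/2=2\pi\mathsf c+O(L^{-c})$. This proves (i). Part (ii) follows from Propositions \ref{prop:quad} and \ref{prop:energy}.

For (iii), Lemma \ref{lem:gauss} gives $\hat\Xi(k)-\hat\zeta(k)\to0$ in probability for each $k$. Moreover,
\[
\frac1n\sum_{i\ne j}G(X_i-X_j)=\sum_{k\ne0}\frac{|\hat\Xi(k)|^2-1}{\Lambda_k}.
\]
In this series, and in the one in \eqref{eq:rep}, the part with $|k|>K$ has variance $O(K^{-2})$ uniformly in $n$. Let $n\to\infty$ and then $K\to\infty$. \qed

\subsection{Proof of Corollary \ref{cor:power}}
The alternatives are contiguous to the null. Therefore Theorem \ref{thm:main}(iii) remains valid under them, and the tails of the last series remain small in probability. Any finite set of real Fourier coefficients of $\Xi$ converges in law to the corresponding $Z_k+u_k$. This gives the limit. The last claim holds because $(Z_k+u_k)^2$ is stochastically strictly larger than $Z_k^2$ when $u_k\ne0$. \qed

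\section{Proofs for Sections 4.1 and 4.2}\label{app:B}

\subsection{Proof of Lemma \ref{lem:gauss}}
Let $\gamma_i$ be independent centered random measures. Heat smoothing at scale $r\le1/2$ followed by Parseval's identity, as in \cite{BL}, gives
\begin{equation}\label{eq:BL}
\E\Big\|\sum\gamma_i\Big\|_*\le Cr\sum\E\|\gamma_i\|_1+C\Big(\log(1/r)\sum\E\|\gamma_i\|_1^2\Big)^{1/2}.
\end{equation}
We first treat $\sqrt{n'}(\hat\nu_{n'}-\lambda)$ for an arbitrary $n'\ge n$, using \eqref{eq:BL} with $r=1/n'$. Divide $\T$ into squares $Q$ of side $a$, and let $\lambda_Q$ be the uniform law on $Q$. Put $N=n'a^2$. Then $N\ge ce^{8\pi q}$ and $\log n'\le L+\log N$, so $N^{-c}\log n'=\nn$.

By \eqref{eq:BL}, replacing the sample size by a Poisson variable of mean $n'$ has a negligible effect. The noise then becomes
\[
\frac1{\sqrt{n'}}\sum_Q\sum_{i\le N_Q}(\delta_{X_{Q,i}}-\lambda_Q)+\sum_Qa\,\frac{N_Q-N}{\sqrt N}\,\lambda_Q ,
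\]
with independent $N_Q\sim\mathrm{Poisson}(N)$ and $X_{Q,i}\sim\lambda_Q$. Let $\eta_1$ be the first term with $N_Q$ replaced by $\lfloor N\rfloor$. Conditionally on the counts, \eqref{eq:BL} shows that the error is negligible.

In the second term, couple $(N_Q-N)/\sqrt N$ with a standard normal variable by the quantile transform. The Berry--Esseen theorem in $L^1$ and the fourth moments bound the mean squared difference by $CN^{-1/3}$. By \eqref{eq:BL}, we may thus replace this term by $\Pi\omega$. Here $\Pi$ averages over the squares, and $\omega$ is a white noise, independent of $\eta_1$, with its zero mode removed.

Let $\zeta$ be the projection of $\omega$ onto $|k|<K_T$, and set $\eta=\eta_1+\Pi(\omega-\zeta)$. Since $\|\Pi\zeta-\zeta\|_*\le Ca\|\zeta\|_1$ is negligible, the approximation holds. Property (b) is clear. Property (c) follows from McDiarmid's inequality for $\eta_1$ and from Gaussian concentration for $\Pi(\omega-\zeta)$. Indeed, moving one point changes $\eta_1$ by at most $Ca/\sqrt{n'}$, and $\|\Pi u\|_*\le C\|u\|_2/K_T$ if $u$ has no frequencies below $K_T$.

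For (a), the upper bound of \cite{AKT} in each square gives $\E\|\eta_1\|_*\le C\sqrt{\log N}$. The $k$th Fourier coefficient of $\Pi(\omega-\zeta)$ has variance at most $Ca^2|k|^2$ for $|k|<K_T$, and at most $1$ in general. These variances sum to at most $a^{-2}$. The expected squared $\dot H^{-1}$ norm is therefore $O(1+\log(1/(aK_T)))=O(q)$. Altogether, $\E\|\eta\|_*\le C\sqrt{q+\log(n'/n)}$.

Taking $n'=n$ settles the one-sample case. For two samples, combine the two decompositions with weights $\sqrt{n'/(n+n')}$ and $-\sqrt{n/(n+n')}$. The second weight absorbs the term $\log(n'/n)$. \qed

\subsection{Proof of Lemma \ref{lem:dec}}
Round the Fourier coefficients of $Y$ to a grid of mesh $n^{-3}$, and put $Y^\circ=0$ if $\|Y\|_1>n$. Since $K_s\le\sqrt n$, the approximation bounds hold. The field $Y^\circ$ takes at most $\exp(CK_s^2L)$ values.

Let $\rho$ be the law of $\xi^t$. By the Bobkov--G\"otze theorem \cite{BG}, property (c) for $\xi^t$ is equivalent to the following statement. Every law $\rho'$ can be coupled with $\rho$ at an expected $\|\cdot\|_*$ distance of at most $CK_t^{-1}\mathsf D_{\mathsf{KL}}(\rho'\|\rho)^{1/2}$.

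Apply this to the conditional law of $\xi^t$ given $(Y^\circ,\zeta_{0,t})$, choosing the couplings measurably \cite[Corollary 5.22]{Villani}. The resulting $\tilde\xi^t$ is independent of $(Y^\circ,\zeta_{0,t})$. Since $\xi^t$ is independent of $\zeta_{0,t}$, the mean relative entropy equals the mutual information of $\xi^t$ and $Y^\circ$ given $\zeta_{0,t}$. This is at most $CK_s^2L$. Hence
\[
\E\|\xi^t-\tilde\xi^t\|_*\le C\sqrt L\,K_s/K_t=\nn .
\]
Finally, sample $(\tilde\zeta_{t,T},\tilde\eta)$ from its conditional law given its sum. \qed

\subsection{Proof of Proposition \ref{prop:hom}}
Write $S=S_{t-q}$. Call a function of $\xi^t$ \emph{stationary} if it commutes with grid translations.

\underline{Step 1: flux correctors.} For each $j$, we construct a stationary flux $J^j$ with $-\nabla\cdot J^j=\xi^t$ and $J^j(\T)=j$ such that
\begin{equation}\label{eq:fluxcorr}
\E\|J^j\|_1\le F_t(j)+\nn(1+|j|),\qquad\E\|SJ^j-j\|_1=\nn(1+|j|).
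\end{equation}
Let $J$ be optimal for $V(\xi^t,j)$, and apply Lemma \ref{lem:dec} to $SJ/(1+|j|)$. Add to $J$ a negligible flux of mean zero, so that the source becomes $\tilde\xi^t$. Then take the conditional expectation given $\tilde\xi^t$.

The result is a function of $\tilde\xi^t$ with the correct source and mean. By Jensen's inequality it obeys the first bound. By independence, its image under $S$ is within $\nn(1+|j|)$ of a deterministic field, in $L^1(\Prob\otimes\lambda)$. Now apply this function to the grid translates of $\xi^t$, translate back, and average. This removes all frequencies $0<|k|<1/a$ from the deterministic field, and \eqref{eq:fluxcorr} follows.

\underline{Step 2: potential correctors.} Fix a vector $g$ with $|g|\le1$. Take a pair $(g_0,\phi)$ with $\int\phi=0$ that attains $H_t(g)$ up to $1/n$. Apply Lemma \ref{lem:dec} to $(g_0,S\phi)$, and take conditional expectations given $\tilde\xi^t$. The constraint is preserved, and the value changes by $\nn$ because $\phi$ is $2$-Lipschitz. Up to a sure error $O(1/n)$, the vector $g_0$ becomes $g$ and $S\phi$ becomes deterministic. Averaging over grid translations gives a stationary $\phi^g$ with $\|S\phi^g\|_\infty\le C/n$. Hence
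\begin{equation}\label{eq:potcorr}
|g+\nabla\phi^g|\le1+C/n,\qquad\|\phi^g\|_\infty\le C/K_{t-q},\qquad\E\xi^t(\phi^g)\ge H_t(g)-\nn .
\end{equation}

\underline{Step 3: patching.} By independence, we may condition on $u$ and $g$. Let $\ell\asymp1/K_{t-2q}$ be dyadic. Let $(\chi_i)$ be the partition of unity by bilinear hat functions on the grid of mesh $\ell$. The grid translates of each $\chi_i$ sum to a constant. Consequently $\E M(\chi_i)=\E M(\T)\int\chi_i$ for every stationary integrable random measure $M$. Let $j_i$ and $g_i$ be the $\chi_i$-averages of $u$ and $g$. For measurability, round them to a very fine countable set.

For (i), write $J^j-J^0-j=\nabla^\perp\psi^j$. Put $\psi_i=(1-S)\psi^{j_i}$, so that $\E\|\psi_i\|_1\le C(\sqrt L+|j_i|)/K_{t-q}$. The flux
\[
J^0+u+\nabla^\perp\sum_i\chi_i\psi_i=\sum_i\chi_iJ^{j_i}+\Big(u-\sum_i\chi_ij_i\Big)-\sum_i\chi_iS\nabla^\perp\psi^{j_i}+\sum_i\psi_i\nabla^\perp\chi_i
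\]
is admissible. The last three terms have expected norm $\nn(1+\|u\|_1)$. For the first of them use Bernstein's inequality, for the second \eqref{eq:fluxcorr}, and for the third $\ell K_{t-q}\ge ce^{4\pi q}$. By \eqref{eq:fluxcorr} and Jensen's inequality, the main term has expected norm at most $\int F_t(u)+\nn(1+\|u\|_1)$.

For (ii), let $\phi=\sum\chi_i\phi^{g_i}$. Then
\[
g+\nabla\phi=\sum\chi_i(g_i+\nabla\phi^{g_i})+\Big(g-\sum\chi_ig_i\Big)+\sum\phi^{g_i}\nabla\chi_i .
\]
By \eqref{eq:potcorr}, this has norm at most $1+\varepsilon$ with $\varepsilon=\nn$. By \eqref{eq:potcorr} and concavity, $\E\xi^t(\phi)\ge\int H_t(g)-\nn$. Since $|g|\le1-1/L$, multiplying $\phi$ by $1-L\varepsilon$ restores the constraint. \qed

\subsection{Proof of Proposition \ref{prop:rec}}
For a positive definite matrix $B$ and a uniform unit vector $\theta$,
\[
\E\frac1{\theta\cdot B\theta}=(\det B)^{-1/2},\qquad\E\frac{\theta\otimes\theta}{(\theta\cdot B\theta)^2}=\tfrac12(\det B)^{-1/2}B^{-1}.
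\]
The second identity is the derivative of the first. Comparing lattice sums with integrals, we get, for $s\ge q$ and $L^{-1}I\le B\le LI$,
\begin{equation}\label{eq:sums}
\sum_{K_s\le|k|<K_t}\frac{k\otimes k}{4\pi^2(k\cdot Bk)^2}=(t-s)(\det B)^{-1/2}B^{-1}+\nn .
\end{equation}

\textbf{Part (i).} Let $t_i=t+3qi$ and $\beta_i=\zeta_{t_{i-1},t_i}$. Then $\xi^t=\xi^{t_1}+\beta_1$, and for every real $\kappa$,
\[
\xi^{t_i}+\kappa\beta_i=\tfrac12(\xi^{t_{i+1}}+2\kappa\beta_i)+\tfrac12(\xi^{t_{i+1}}+2\beta_{i+1}).
\]
Iterating $I=\lceil q\rceil$ times gives
\[
\xi^t=\sum_{i=1}^I2^{-i}(\xi^{t_{i+1}}+\kappa_i\beta_i)+2^{-I}(\xi^{t_{I+1}}+2\beta_{I+1}),\qquad\kappa_i\in\{2,4\}.
\]
Now use the convexity of $V$. The last term contributes $\nn(1+\E\|u\|_1)$. To the $i$th term, apply Proposition \ref{prop:hom}(i) at level $t_{i+1}$ with the field $u+\kappa_ib[\beta_i]$, which has level $t_{i+1}-3q$. By \eqref{eq:sums}, $\kappa_ib[\beta_i](x)$ is Gaussian with covariance at most $50qI$, and it is independent of $u$. Since $F_{t_{i+1}}\le F_t$ and $F_t$ is convex, the claim follows.

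\textbf{Part (ii).} Define $u$ by $\hat u(0)=j$ and
\[
\hat u(k)=\frac{i\,\Sigma k}{2\pi\,k\cdot\Sigma k}\,\hat\zeta_{s,t}(k),\qquad k\ne0 .
\]
Then $-\nabla\cdot u=\zeta_{s,t}$. By \eqref{eq:sums}, $u(x)$ is Gaussian with mean $j$ and covariance $(t-s)\Sigma+\nn$. Apply Part (i).

\textbf{Part (iii).} Put $t'=t-4q$ and $\hat\psi(k)=\hat\zeta_{s,t'}(k)/(4\pi^2k\cdot Bk)$. By \eqref{eq:sums}, $\nabla\psi(x)$ has covariance $\Gamma+\nn$, and $\E\zeta_{s,t'}(\psi)=2v(\det B)^{-1/2}+\nn$.

We use Lipschitz truncation \cite{AF}. For every $\kappa>0$, there is a $C\kappa$-Lipschitz function that equals $\psi$ outside a set of measure at most $C_p\kappa^{-p}\int|\nabla\psi|^p$, for all $p\ge2$. Take $\kappa=c(1-|g|)$, and mollify the truncation at scale $1/K_{t-3q}$ with a nonnegative kernel. We obtain a function $\psi'$ of $\zeta_{s,t'}$ with
\[
|\nabla\psi'|\le\tfrac12(1-|g|),\qquad|D^2\psi'|\le CK_{t-3q},\qquad\E\|\nabla\psi'-\nabla\psi\|_2^2=\nn .
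\]
The last bound uses the assumption on $\Gamma$ with $p$ arbitrarily large, and the fact that $\psi$ has level $t-4q$.

Apply Proposition \ref{prop:hom}(ii) to $g+\nabla\psi'$, and let $\phi$ be the resulting function. The pair $(g,\psi'+\phi)$ is admissible for $H_s(g)$. By independence, $\E\zeta_{t',t}(\psi'+\phi)=\E\xi^t(\psi')=0$. The term $\zeta_{s,t'}(\phi)$ is negligible by the bound on $\|\phi\|_\infty$. Therefore
\[
H_s(g)\ge\E\int H_t(g+\nabla\psi')+2v(\det B)^{-1/2}-\nn .
\]
The concave function $H_t$ is $L^C$-Lipschitz within distance $\frac34(1-|g|)$ of $g$, and $|\Gamma^{1/2}Z|$ exceeds this distance with probability $\nn$. So we may replace $\nabla\psi'$ by $\Gamma^{1/2}Z$. \qed

\section{Proofs for Section 4.3}\label{app:C}

\subsection{Proof of Proposition \ref{prop:first}}
Let $\beta=L^{-\delta}$ and $v=\beta^{C_0}T$. We first choose $C_0$ large, and then $\delta>0$ small enough that $v\ge\sqrt L$. Exponents denoted by $C$ do not depend on $C_0$. Put $\tau_t=T-t+\beta T$. We prove
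\begin{equation}\label{eq:barrier}
F_t(j)\le\bar F(\tau_t,j)+e_t+\nn|j|,\qquad H_t(g)\ge\sqrt{\tau_t}\,h(g)-e_t
\end{equation}
by induction from $t$ to $s=t-v$. For $t\ge T-2v$, both bounds hold with $e_t=C\sqrt{\beta T}$, by \eqref{eq:crude} and $H_t\ge0$. In the inductive step, write $\tau=\tau_t\in[\beta T,2T]$.

\underline{Upper bound.} We use Proposition \ref{prop:rec}(ii). Since $D^2\bar F\le C/\sqrt\tau$, the term $\sqrt{50q}\,Z$ costs at most $Cq/\sqrt{\beta T}$.

If $|j|\le\sqrt\tau/\beta$, let $M=D^2\bar F(\tau,j)$ and $\Sigma=(\det M)^{1/2}M^{-1}$. By Lemma \ref{lem:profile}, $\|\Sigma\|\le\beta^{-C}$, and $|D^3\bar F|\le\beta^{-C}/T$ within distance $\sqrt\tau$ of $j$. The Gaussian increment leaves this region with probability $\nn$. Since $\frac12\operatorname{tr}(\Sigma M)=(\det M)^{1/2}=\partial_\tau\bar F$, Taylor's formula gives
\[
\E\bar F(\tau,j+\sqrt v\,\Sigma^{1/2}Z')\le\bar F(\tau+v,j)+\beta^{-C}v^{3/2}/T .
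\]
If $|j|>\sqrt\tau/\beta$, take $\Sigma=I$. Because $D^2\bar F\le C/|j|$ and $\bar F$ increases in $\tau$, the left-hand side is then at most $\bar F(\tau+v,j)+Cv\sqrt{\beta/T}$.

\underline{Lower bound.} If $h(g)\le\beta$, the claim follows from $H_s\ge0$. Otherwise, Lemma \ref{lem:profile}(i) gives $1-|g|\ge\beta^2/4$, and $h\ge\beta/2$ within distance $c\beta^2$ of $g$. Apply Proposition \ref{prop:rec}(iii) with $B=-\sqrt\tau D^2h(g)$. Its hypothesis holds because $\|\Gamma\|\le Cv/\tau\le C\beta^{C_0-1}$. We have
\[
\tfrac12\operatorname{tr}(B\Gamma)=(v-4q)(\det B)^{-1/2},\qquad(\det B)^{-1/2}=\frac{h(g)}{2\sqrt\tau}.
\]
Taylor's formula and the inequality $\sqrt\tau+v/(2\sqrt\tau)\ge\sqrt{\tau+v}$ now give
\[
H_s(g)\ge\sqrt{\tau+v}\,h(g)-e_t-\beta^{-C}v^{3/2}/T-Cq/\sqrt{\beta T}.
\]

There are at most $T/v$ steps. Hence \eqref{eq:barrier} holds with
\[
e_t\le C\sqrt T\Big(\sqrt\beta+\beta^{C_0/2-C}+\frac q{v\sqrt\beta}\Big)\le C\sqrt{\beta T}.
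\]
By duality, the second bound in \eqref{eq:barrier} gives $F_t\ge\bar F(\tau_t,\cdot)-e_t$. Finally, $0\le\bar F(\tau_t,\cdot)-\bar F(T-t,\cdot)\le c_*\sqrt{\beta T}$. Take $\alpha_0=\delta/2$. \qed

\subsection{Proof of Proposition \ref{prop:quad}}
Let $\epsilon=L^{-\alpha_0/3}=m^{-10}$ and $\theta=\epsilon^{1/5000}$, so that $A=\theta^{-5}$. Given $(\se,\sigma)$, put
\[
u_t(j)=\frac{F_t(j)-\se}\sigma-\tfrac12|j|^2+t .
\]
Call $r$ \emph{flat} for $(\se,\sigma)$ if $|u_t(j)|\le\epsilon r^2$ for all $|j|\le r$ and $q\le t\le r^2$.

Let $r_0=L^{1/2-\alpha_0/4}$, $\se_0=c_*\sqrt T$ and $\sigma_0=c_*/(2\sqrt T)$. Expand $\bar F$ at $(T,0)$, with remainder $O(r_0^4T^{-3/2})$. Proposition \ref{prop:first} then shows that $r_0$ is flat for $(\se_0,\sigma_0)$.

\smallskip
\emph{Claim.} Let $r\le r_0$ be flat for $(\se,\sigma)$, where $\sigma/\sigma_0\in[\frac12,2]$ and $\omega:=\epsilon r^2\ge A$. Then $\theta r$ is flat for some $(\se',\sigma')$ with $|\se'-\se|\le C\sigma\omega$ and $|\sigma'/\sigma-1|\le C\epsilon q$.

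\smallskip
\underline{Step 1: comparison with the heat equation.} For $|y|\le r/2$, define
\begin{equation}\label{eq:moreau}
\tilde u_t(y)=\inf_j\big[u_t(j)+\tfrac12|j-y|^2\big]=\frac{H_t(\sigma y)-\se}\sigma+\tfrac12|y|^2+t .
\end{equation}
The function being minimized is convex. By flatness, the infimum is therefore attained within distance $3\sqrt\omega$ of $y$, and $-\omega\le\tilde u_t\le u_t\le\omega$. From now on, set both functions to zero outside $\{|j|\le r/2\}$.

Write $P_vu=\E u(\cdot+\sqrt vZ)$. Let $q\le s<t\le r^2/q$ with $t-s\ge\omega$. Apply Proposition \ref{prop:rec}(ii) with $\Sigma=I$, and Proposition \ref{prop:rec}(iii) with $B=I/\sigma$. A Gaussian increment of variance at most $2r^2/q$ exceeds $r/8$ with probability $\nn$. So, on $\{|j|\le r/4\}$,
\[
u_s\le P_{t-s+50q}u_t+Cq,\qquad\tilde u_s\ge P_{t-s-4q}\tilde u_t-Cq .
\]
Since $|\partial_vP_vu|\le C\omega/v$ whenever $|u|\le\omega$, this simplifies to
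\begin{equation}\label{eq:heat}
P_{t-s}\tilde u_t-Cq\le\tilde u_s\le u_s\le P_{t-s}u_t+Cq\qquad\text{on }\{|j|\le r/4\}.
\end{equation}

\underline{Step 2: a level at which $u_t$ and $\tilde u_t$ are close.} Let $v=\epsilon^{2/3}r^2$. Take levels $t_i$ with spacing $v$ in $[r^2/(2q),r^2/q]$. There are at least $c\epsilon^{-2/3}/q$ of them. By \eqref{eq:heat}, the functions
\[
\mathsf d_i=P_vu_{t_{i+1}}+Cq-u_{t_i}
\]
are nonnegative on $\{|j|\le r/4\}$. Apart from the terms $Cq$, the sum $\sum_iP_{t_i}\mathsf d_i(0)$ telescopes to at most $2\omega$. Hence, for some $t=t_i$ and $\mathsf d=\mathsf d_i$,
\[
P_t\mathsf d(0)\le C(\omega q\epsilon^{2/3}+q).
\]

Let $|y|\le r/8$. Since $u_t+\frac12|\cdot|^2$ is convex, there is $p\in\R^2$ with $u_t(y+z)\ge u_t(y)+p\cdot z-\frac12|z|^2$ for $|z|\le r/8$. Since $|\nabla P_vu_{t+v}|\le C\omega/\sqrt v$, we also have
\[
u_t(y+z)\le u_t(y)+\mathsf d(y)+C\omega|z|/\sqrt v .
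\]
Taking $z$ parallel to $p$ with $|z|=\sqrt{\mathsf d(y)}$, or letting $z\to0$ if $\mathsf d(y)=0$, gives $|p|\le2\sqrt{\mathsf d(y)}+C\omega/\sqrt v$. By \eqref{eq:moreau}, $u_t(y)-\tilde u_t(y)\le3\sqrt\omega\,|p|$. Integrating against the heat kernel, we obtain
\[
P_t(u_t-\tilde u_t)(0)\le C\omega\epsilon^{1/6}+C\sqrt{q\omega}=o(\theta^2\omega),
\]
where we used $\omega\ge\theta^{-5}$.

\underline{Step 3: improvement.} Let $|j|\le\theta r$ and $q\le s\le\theta^2r^2$. On the support of $u_t-\tilde u_t$, the kernel of $P_{t-s}$ centered at $j$ is at most $C$ times the kernel of $P_t$ centered at $0$. By \eqref{eq:heat} and Step 2,
\[
u_s(j)=P_{t-s}u_t(j)+o(\theta^2\omega).
\]
The function $P_{t-s}u_t(j)$ solves the backward heat equation in $(s,j)$ and is invariant under rotation by $\pi/2$. Taylor's formula therefore gives
\[
P_{t-s}u_t(j)=\beta_0+\beta_1\big(\tfrac12|j|^2-s\big)+O(\omega\theta^3q^2),\qquad|\beta_0|\le\omega,\quad|\beta_1|\le C\epsilon q .
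\]
The claim follows with $\se'=\se+\sigma\beta_0$ and $\sigma'=\sigma(1+\beta_1)$.

\underline{Step 4: iteration.} Apply the claim at the radii $r_i=\theta^ir_0$, obtaining pairs $(\se_i,\sigma_i)$. Stop at the first radius $r_*$ with $\epsilon r_*^2<A$. The number of steps is bounded. Since $\epsilon r_*^2\ge\theta^2A\ge1$, we have $r_*\ge m^5$. Let $(\se,\sigma)$ be the last pair. It has the stated asymptotics. Flatness and \eqref{eq:moreau} give \eqref{eq:Hlow}, and they give \eqref{eq:Fup} for $|j|\le r_*$.

For $\theta r_i<|j|\le r_i$ with $r_i>r_*$, use flatness at $r_i$. The flatness error and $|\se_i-\se|$ are both at most $C\sigma\epsilon\theta^{-2}|j|^2=o(\sigma|j|^2)$. Also $\sigma_i/\sigma\to1$ and $t\le|j|^2$. This gives \eqref{eq:Fup}. For $|j|>r_0$, argue in the same way from Proposition \ref{prop:first} and the bound $\bar F(T-t,j)\le\se_0+\frac12\sigma_0|j|^2$, which follows from Lemma \ref{lem:profile}(ii). \qed

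\section{Proofs for Section 4.4}\label{app:D}

\subsection{Proof of Proposition \ref{prop:energy}}
Put $t=m+q$. Recall that $\E\int|b_t|^2=2t+O(1)$. Recall also that $S_mb[\xi]-S_mb_t=S_mb[\eta]$ is negligible in every $L^p$.

\underline{Step 1: the potential.} Let $z=\frac19S_mv_m$. Testing with $\phi$ gives
\[
\|\xi-\nabla\cdot z\|_*\ge\|\xi\|_*+\int z\cdot\nabla\phi=\|\xi\|_*+\sigma\int z\cdot b[\xi]+\frac\sigma9\int|v_m|^2 .
\]
To bound the left-hand side, apply Lemma \ref{lem:dec} to $z$ at level $t$. Then apply Proposition \ref{prop:rec}(i) to $\tilde\xi^t$ with $u=b_t+z^\circ$. This gives
\[
\E\|\xi-\nabla\cdot z\|_*\le\E\int F_t(b'+z)+\nn,\qquad b'=b_t+\sqrt{50q}\,Z .
\]
We have
\[
|b'+z|^2\mathbf 1_{\{|b'+z|>m^5\}}\le4|z|^2+4|b'|^2\mathbf 1_{\{|b'|>m^5/2\}},
\]
and the last term is negligible. By \eqref{eq:Fup},
\[
\E\|\xi-\nabla\cdot z\|_*\le\se+\sigma\,\E\int\big(z\cdot b_t+\tfrac92|z|^2\big)+C\sigma A .
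\]
The cross terms in the two bounds cancel up to $\nn$, and $\|z\|_2\le\|v_m\|_2/9$. Hence
\begin{equation}\label{eq:E1}
\E\|\xi\|_*+\frac\sigma{18}\,\E\int|v_m|^2\le\se+C\sigma A .
\end{equation}

\underline{Step 2: the flux.} Let $y=w_m\min\{1,m^4/|w_m|\}$, and now put $z=S_my$. Then $|z|\le Cm^4$ and $\|z\|_2^2\le\|y\|_2^2\le\int y\cdot w_m$. Apply Lemma \ref{lem:dec} to $z$ at level $t$.

The Gaussian field $b_t$ has level $t$ and variance $O(m)$. Thus $\E\|b_t\|_\infty\le Cm$, and $\|b_t\|_\infty\le m^2$ outside an event of probability $\nn$. Set $g=0$ on that event, and $g=\sigma(b_t+z^\circ)$ otherwise. Apply Proposition \ref{prop:hom}(ii) to $g$ and $\tilde\xi^{t+3q}$, and let $\phi'$ be the resulting function. Since $|g+\nabla\phi'|\le1$, mollification gives
\[
\|\xi\|_*=\|J\|_1\ge\int g\cdot dJ+\xi(\phi').
\]
Decompose
\[
\xi=\zeta_{0,t}+(\xi^t-\tilde\xi^t)+\tilde\zeta_{t,t+3q}+\tilde\xi^{t+3q}.
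\]
The first two terms pair negligibly with $\phi'$, because $\|\phi'\|_\infty\le C/K_{t+2q}$ and $\phi'$ is $2$-Lipschitz. The third term is centered and independent of $\phi'$. By \eqref{eq:Hlow},
\[
\E\xi(\phi')\ge\se-\sigma\,\E\int\tfrac12|b_t+z|^2-\sigma t-C\sigma A .
\]
Moreover, $\E\int b_t\cdot dJ=\E\int|b_t|^2$ and $\int z\cdot dJ=\int z\cdot b[\xi]+\int y\cdot w_m$. Adding the contributions gives
\begin{equation}\label{eq:E2}
\E\|\xi\|_*\ge\se-C\sigma A+\frac\sigma2\,\E\int y\cdot w_m .
\end{equation}
Since $y\cdot w_m=\min\{|w_m|^2,m^4|w_m|\}$, the proposition follows from \eqref{eq:E1} and \eqref{eq:E2}. \qed

\subsection{Proof of Proposition \ref{prop:linear}}
Put $D=m^{1/10}$.

\underline{Step 1: a quiet range of scales.} By Proposition \ref{prop:energy}, we can write $w_m=w'+w''$ with $\E\|w'\|_2^2\le CA$ and $\E\|w''\|_1\le CAm^{-4}$. The interval $[m/2,m-1]$ contains $cm/D$ disjoint intervals of the form $[s-1,s+2D]$. They correspond to disjoint frequency bands. By orthogonality, there is one such $s$ for which
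\begin{equation}\label{eq:quiet}
\big(\E\|v_{t'}-v_s\|_2^2\big)^{1/2}+\E\|w_{t'}-w_s\|_1\le C(AD/m)^{1/2},\qquad s\le t'\le s+2D .
\end{equation}
Set $s_1=s+q$, $s_2=s_1+D$, $t=s_2+q$ and $\ell=1/K_t$. A superscript $\sharp$ denotes the application of $S_{t+q}$. Note that $t+q\le s+2D$.

\underline{Step 2: two coupled copies.} Apply Lemma \ref{lem:dec} to $(v_s,w_s)$ at level $s_1$. This yields three independent objects:
\[
\mathcal U=(v_s^\circ,w_s^\circ,\zeta_{0,s_1}),\qquad\tilde\zeta_{s_1,s_2},\qquad\tilde\xi^{s_2}.
\]
Let $\gamma=\zeta_{0,s_1}+\tilde\zeta_{s_1,s_2}$. Then $\xi-\gamma-\tilde\xi^{s_2}$ is negligible in $\|\cdot\|_*$. For $x\in\T$, put
\[
z(x)=b[\gamma](x)+\tfrac12(v_s^\circ+w_s^\circ)(x),\qquad r(x)=\tfrac12(v_s^\circ-w_s^\circ)(x).
\]
For $y$ in the ball $B_x$ of radius $\ell$ about $x$, define
\begin{align*}
e_1(x,y)&=\sigma^{-1}\nabla\phi^\sharp(y)-b[\tilde\xi^{s_2}]^\sharp(y)-z(x)-r(x),\\
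e_2(x,y)&=J^\sharp(y)-b[\tilde\xi^{s_2}]^\sharp(y)-z(x)+r(x).
\end{align*}
Give $x$ the law $\lambda$, and let $y$ be uniform in $B_x$. By \eqref{eq:CZ} and Bernstein's inequality, $e_1$ and $e_2$ differ from $(v_{t+q}-v_s)(y)$ and $(w_{t+q}-w_s)(y)$ by terms that are negligible in $L^1$. For $e_1$, these terms and $e_1$ itself have $L^4$ norm at most $C\sqrt L$. Now $(AD/m)^{1/2}=m^{-0.445}$, and $L$ is a fixed power of $m$. By \eqref{eq:quiet} and interpolation, there is a fixed $p>2$ with
\[
(\E|e_1|^p)^{1/p}+\E|e_2|\le Cm^{-2/5}.
\]
Define the event
\[
\mathcal G_x=\big\{(\avg_{B_x}|e_1|^p)^{1/p}\le1/D,\ \ \avg_{B_x}|e_2|\le1/D\big\}.
\]
By Markov's inequality,
\begin{equation}\label{eq:bad}
\int\Prob(\mathcal G_x^c)\,dx\le Cm^{-3/10}.
\end{equation}

Take a second copy of all these variables, conditionally independent of the first given $\tilde\xi^{s_2}$. We mark it with a prime and write $[X]=X-X'$. The pair $(\mathcal U',\tilde\zeta'_{s_1,s_2})$ is independent of $\tilde\xi^{s_2}$, so it is independent of the whole first copy. The same holds with the roles exchanged.

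\underline{Step 3: local monotonicity.} For smooth $\chi\ge0$ and $1$-Lipschitz $\psi$, mollification gives
\[
\xi(\chi\psi)-\int\psi\nabla\chi\cdot dJ\le\int\chi\,d|J| .
\]
Equality holds for $\psi=\phi$. Indeed, the inequalities for $\chi$ and $\|\chi\|_\infty-\chi$ add up to a multiple of the identity $\xi(\phi)=\|J\|_1$. Apply this to both copies and to both potentials. With $\psi=[\phi]-[\phi](x)$ and any $\mathbf c\in\R^2$, we get
\begin{equation}\label{eq:mono}
0\le\Big(\int\chi\nabla\psi\Big)\cdot\mathbf c-\int\psi\nabla\chi\cdot(d[J]-\mathbf c\,d\lambda)+[\xi](\chi\psi).
\end{equation}
Let $\chi$ be a standard bump function on $B_x$ with $\int\chi=1$, and choose $\mathbf c=[z](x)-[r](x)$. We now discard terms whose expected absolute value, integrated over $x$, is $\nn$.

The function $\chi\psi$ is bounded by $C/\ell$ and is $C\ell^{-2}$-Lipschitz. We have $[\xi]=[\gamma]-\nabla\cdot E$ with $\|E\|_1$ negligible. So the last term of \eqref{eq:mono}, integrated over $x$, is at most $C\ell\|[\gamma]\|_1+C\|E\|_1$. This is negligible because $\E\|\gamma\|_1\le CK_{s_2}$.

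The field $\psi\nabla\chi$ is $C\ell^{-3}$-Lipschitz and is supported in $B_x$. Replacing $[J]$ by $[J]^\sharp$ therefore costs at most $C(K_t/K_{t+q})\|[J]\|_1$ after integration over $x$. Replacing $[\phi]$ by $[\phi]^\sharp$ is also negligible, since the two differ by at most $C/K_{t+q}$.

By Morrey's inequality on $B_x$, we conclude that
\[
0\le\Big(\int\chi\nabla[\phi]^\sharp\Big)\cdot\mathbf c+C\big(\avg_{B_x}|\nabla[\phi]^\sharp|^p\big)^{1/p}\avg_{B_x}\big|[J]^\sharp-\mathbf c\big|+N_x ,
\]
where $N_x\ge0$ and $\int\E N_x\,dx=\nn$. The shared noise cancels between the copies. So on $B_x$,
\[
\sigma^{-1}\nabla[\phi]^\sharp=[z](x)+[r](x)+[e_1],\qquad[J]^\sharp-\mathbf c=[e_2].
\]
Fix $x$ and omit it from the notation. On $\mathcal G\cap\mathcal G'$, we obtain
\[
|[r]|^2\le|[z]|^2+\frac CD\Big(|[z]|+|[r]|+\frac1D\Big)+\frac N\sigma .
\]
Hence there is a constant $C_1$ such that
\begin{equation}\label{eq:minty}
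|[r]|\le C_1/D\qquad\text{on }\ \mathcal G\cap\mathcal G'\cap\{|[z]|\le1/D\}\cap\{N\le\sigma/D^2\}.
\end{equation}

\underline{Step 4: $r$ is almost a function of $b_{s_1}$.} Keep $x$ fixed. Let $\mathcal F=\{|v_s^\circ|+|w_s^\circ|\le\sqrt D\}$. Tile $\R^2$ by squares $Q$ of side $\sqrt D$, and define
\[
\mathcal E=\mathcal F\cap\mathcal F'\cap\{b_{s_1}\text{ and }b'_{s_1}\text{ lie in the same square}\}\cap\{|[r]|>C_1/D\}.
\]
This event is determined by $(\mathcal U,\mathcal U')$. Given these variables, $[z]$ is Gaussian with covariance $(2D+\nn)I$. On $\mathcal E$, its conditional mean is $O(\sqrt D)$. Therefore
\[
\Prob(\mathcal E,\ |[z]|\le1/D)\ge cD^{-3}\,\Prob(\mathcal E).
\]

Next, on $\mathcal F'$, the conditional density of $z'$ given $\mathcal U'$ is bounded at each point $y$ by $CD^{-1}\exp(-c|y-b'_{s_1}|^2/D)$. The Gaussian vector $b'_{s_1}$ has density at most $C/m$. So, for every $y$,
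\[
\Prob(\mathcal F',\ |z'-y|\le1/D)\le\frac C{mD^2}.
\]
Since $(\mathcal F',z')$ is independent of the first copy, it follows that
\[
\Prob(\mathcal G^c,\ \mathcal F',\ |[z]|\le1/D)\le\frac{C\,\Prob(\mathcal G^c)}{mD^2}.
\]
The same bound holds with the copies exchanged. Combining these estimates with \eqref{eq:minty} gives
\begin{equation}\label{eq:PE}
\Prob(\mathcal E)\le C\frac Dm\,\Prob(\mathcal G^c)+CD^3\,\Prob(N>\sigma/D^2).
\end{equation}

Let $\mathcal F_Q=\mathcal F\cap\{b_{s_1}\in Q\}$, $p_Q=\Prob(\mathcal F_Q)$ and $\epsilon_Q=\Prob(\mathcal E\cap\mathcal F_Q)$. Then $\epsilon_Q\le p_Q^2$. Define $R$ on $Q$ to be $\E[r\mid\mathcal F_Q]$, or zero if $p_Q=0$, so that $|R|\le\sqrt D$. As $\mathcal U$ and $\mathcal U'$ are independent,
\[
\E\big[|r-R(b_{s_1})|\mathbf 1_{\mathcal F_Q}\big]\le\frac{\E\big[|[r]|\mathbf 1_{\mathcal F_Q\cap\mathcal F_Q'}\big]}{p_Q}\le\frac{C_1}Dp_Q+C\sqrt{D\epsilon_Q}.
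\]
Outside an event of probability $\nn$, we have $|b_{s_1}|\le\sqrt{mq}$, and at most $Cmq/D$ squares meet this disc. By the Cauchy--Schwarz inequality,
\[
\E|r-R(b_{s_1})|\le\frac{C_1}D+C\sqrt{mq\,\Prob(\mathcal E)}+C\,\E\big[(|v_s^\circ|+|w_s^\circ|)\mathbf 1_{\mathcal F^c}\big]+\nn .
\]
Now integrate over $x$, writing $R_x$ for $R$. By \eqref{eq:bad} and \eqref{eq:PE}, the second term contributes at most $C\sqrt q\,m^{-1/10}$. By Proposition \ref{prop:energy} and the decomposition $w_m=w'+w''$, the third contributes at most $CA/\sqrt D$. Thus
\begin{equation}\label{eq:R}
\E\int\big|r(x)-R_x(b_{s_1}(x))\big|\,dx\le Cm^{-1/25}.
\end{equation}

\underline{Step 5: low frequencies.} Let $\varrho(x-y)$ be the operator norm of the correlation matrix between $b_{s_1}(x)$ and $b_{s_1}(y)$. By Parseval's identity, $\|\varrho\|_2\le Cm^{-1}(\sum_{k\ne0}\Lambda_k^{-2})^{1/2}\le C/m$. Gebelein's inequality \cite[Chapter 10]{Janson} states that the correlation between any two square-integrable functions of these Gaussian vectors is at most $\varrho(x-y)$. Hence every Fourier coefficient of $x\mapsto R_x(b_{s_1}(x))$ has variance at most $CD/m$.

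By \eqref{eq:R}, each Fourier coefficient of $v_s-w_s$ is therefore within $Cm^{-1/25}$ of a constant in $L^1(\Prob)$. Since $v_s$ is a gradient and $w_s$ is divergence free, $\hat v_s(k)$ is the component of that coefficient parallel to $k$. By invariance under grid translations, $\E\hat v_s(k)=0$. It follows that
\[
\E|\hat v_s(k)|\le Cm^{-1/25},\qquad k\ne0 .
\]

Finally, we split $\sigma^{-1}\phi-(-\Delta)^{-1}\zeta$ into three frequency ranges. For $|k|\le K_m/2$, the field $\eta$ contributes negligibly, so the gradient of this function agrees with $v_m$ up to a negligible error.
\begin{itemize}
\item For $|k|\le m^{1/50}$ we have $\hat v_m(k)=\hat v_s(k)$. The expected $L^2$ norm of this part is at most $Cm^{-1/25}\sum_{0<|k|\le m^{1/50}}|k|^{-1}\le Cm^{-1/50}$.
\item For $m^{1/50}<|k|\le K_m/2$, Proposition \ref{prop:energy} gives the bound $C\sqrt A\,m^{-1/50}\le Cm^{-1/100}$.
\item For $|k|>K_m/2$, both $\sigma^{-1}\phi$ and $(-\Delta)^{-1}\zeta$ have expected $L^2$ norm at most $C\sqrt L/K_m=\nn$.
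\end{itemize}
Adding the three bounds completes the proof. \qed

\end{document}
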